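\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\oM}{\overline{M}}
\newcommand{\ocM}{\overline{\mathcal{M}}}
\newcommand{\Curves}{\mathcal{C}urves}
\newcommand{\git}{/\!\!/}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
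\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\length}{length}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{The Hassett--Keel program along the trigonal locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every genus $g\geq 7$ we construct, Zariski locally, the flips of the Hassett--Keel program that remove trigonal curves. A general trigonal curve of Maroni invariant $m\leq (g-4)/3$ is removed at $\alpha=\frac{3g+5m+36}{21g+9m+18}$. Near this curve the log canonical models at the wall and on both sides of it are good moduli spaces of smooth open substacks of the stack of curves. For $m>0$ the new curves are Gorenstein and non-reduced. For $m=0$ they include ropes, which are nowhere Gorenstein. We also show that for $g\equiv 3 \pmod 6$ the general tetragonal curve is removed exactly at $\alpha=\frac{30}{13g+15}$.
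\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ocM_g$ be the stack of stable curves of genus $g$, with Hodge class $\lambda$ and boundary $\delta$. For $\alpha\in[0,1]\cap\bQ$ put
\[
D_\alpha:=K_{\ocM_g}+\alpha\delta=13\lambda-(2-\alpha)\delta,\qquad
\oM_g(\alpha):=\Proj\bigoplus_{k\geq 0}H^0(\ocM_g,\lfloor kD_\alpha\rfloor).
\]
The aim of the \emph{Hassett--Keel program} is to realize these log canonical models as moduli spaces of curves, and in this way to reach the canonical model $\oM_g(0)$.

In arbitrary genus only the beginning of the program is known. The range $\alpha>\frac23-\epsilon$ is treated in \cite{HH09,HH13,AFSvdW}; see \cite{AHL,GMP,TV} for recent work by intrinsic methods. For smaller $\alpha$ one knows that the hyperelliptic locus enters the base locus at $\alpha=\frac{3g+8}{8g+4}$ \cite{CH,CLV}. The program is complete for $g\leq 4$. The last of these cases was finished by Ascher, DeVleming, Liu and Wang \cite{ADLW}, who construct each missing wall crossing on an open neighborhood of its center. In genus four the program ends with the walls $\alpha=\frac{29}{60}$ and $\alpha=\frac{8}{17}$ \cite{Fed12,CMJL}. The first removes the general curve on a quadric cone, and the second removes the general curve on a smooth quadric.

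In this paper we construct the analogues of these two wall crossings in every genus $g\geq 7$. Recall that the canonical model of a trigonal curve lies on a scroll isomorphic to a Hirzebruch surface $\bF_m$. The integer $m\equiv g\pmod 2$ is its \emph{Maroni invariant}.

\begin{thm}\label{thm:main}
Let $g\geq 7$ and $0\leq m\leq \frac{g-4}{3}$ with $m\equiv g\pmod 2$. Put
\[
\alpha_m=\frac{3g+5m+36}{21g+9m+18},\qquad N=\frac{g+2-3m}{2},\qquad b=\frac{g-2+m}{2}.
\]
Let $C$ be a smooth trigonal curve of genus $g$ and Maroni invariant $m$. If $m>0$, assume that $C$ is transverse to the negative section of $\bF_m$. Then $[C]$ has a smooth open neighborhood $\cU$ in the stack of Cohen--Macaulay curves which fits into a diagram
\begin{equation}\label{eq:wall}
\begin{tikzcd}
\cU^+\arrow[d]\arrow[r,hook] & \cU\arrow[d] & \cU^-\arrow[d]\arrow[l,hook']\\
U^+\arrow[r] & U & U^-\arrow[l]
\end{tikzcd}
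\end{equation}
Here $U$ is open in $\oM_g(\alpha_m)$, and $U^{\pm}$ is its preimage in $\oM_g(\alpha_m\pm\epsilon)$ for $0<\epsilon\ll1$. The substacks $\cU^\pm$ are open, each vertical arrow is a good moduli space, and $U^+\dashrightarrow U^-$ is a flip. The curve $C$ lies in $\cU^+\setminus\cU^-$.
\begin{enumerate}
\item If $m>0$, then $C$ specializes to a closed point $Z$ of $\cU$, which is a triple rational normal curve of degree $b$ with $N$ lines attached. The curves in $\cU\setminus\cU^-$ are divisors on $\bF_m$, and the curves in $\cU\setminus\cU^+$ are Gorenstein and non-reduced. The fibers of $U^+$ and $U^-$ over $[Z]$ are finite quotients of
\[
\bP(1^{N},2^{b+3},3^{b+m+3})\quad\text{and}\quad \bP(1^{b-2},2^{b-1}).
\]
\item If $m=0$, then $C$ specializes to a closed point of $\cU$, the split rope on $\bP^1$ with conormal bundle $\cO(-N)^{\oplus2}$. The morphism $U^+\to U$ contracts the GIT quotient of curves of bidegree $(N,3)$ on $\bP^1\times\bP^1$. The morphism $U^-\to U$ contracts the GIT quotient of non-split ropes with the same conormal bundle.
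\end{enumerate}
In particular, $[C]$ lies in the stable base locus of $D_\alpha$ if and only if $\alpha<\alpha_m$.
\end{thm}

The numbers $\alpha_m$ increase strictly with $m$, so the theorem gives about $g/6$ walls in genus $g$. As $g$ grows they fill out the interval $[\frac17,\frac7{36}]$. Our second result locates a wall which is much closer to the canonical model.

\begin{thm}\label{thm:tet}
Let $g\geq 9$ with $g\equiv3\pmod 6$, and put $\alpha_{\rm tet}=\frac{30}{13g+15}$. A general tetragonal curve lies in the stable base locus of $D_\alpha$ if and only if $\alpha<\alpha_{\rm tet}$. The map $\oM_g\dashrightarrow\oM_g(\alpha)$ contracts the tetragonal locus to a point for $\alpha=\alpha_{\rm tet}$, but not for $\alpha>\alpha_{\rm tet}$. In particular, the positive walls of the Hassett--Keel program accumulate at $0$ as $g\to\infty$.
\end{thm}

\begin{table}[htbp]\renewcommand{\arraystretch}{1.7}
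\caption{The walls studied in this paper}
\begin{tabular}{|c|c|l|l|}
\hline
$\alpha$ & \textbf{Slope} & \textbf{Locus removed} & \textbf{Curves introduced}\\ \hline\hline
$\frac{3g+5m+36}{21g+9m+18}$ & $7+\frac{18+2m}{3g+m}$ & trigonal, $m>0$ & triple curves with lines\\
$\frac{g+12}{7g+6}$ & $7+\frac6g$ & trigonal, $m=0$ & ropes\\
$\frac{30}{13g+15}$ & $\frac{13}{2}+\frac{15}{2g}$ & tetragonal, $g\equiv 3\ (6)$ & not determined\\ \hline
\end{tabular}
\end{table}

\begin{rem}[Earlier work and expectations]
The slopes for $m=0$ and $m=1$ are the sharp bounds for sweeping families of trigonal curves, due to Stankova-Frenkel \cite{Sta} and Deopurkar--Patel \cite{DP}. The tetragonal slope is Patel's bound for sweeping families \cite{Pat}. Such families show that a locus lies in the base locus below the given slope; see also \cite{Far}. For the converse one needs divisors on $\ocM_g$ itself. When $m=0$ these come from the second Hilbert point, as shown by Fedorchuk--Jensen \cite{FJ}.

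For $(g,m)=(4,2)$ and $(4,0)$ the formula for $\alpha_m$ returns $\frac{29}{60}$ and $\frac8{17}$. For $(g,m)=(5,1)$ it returns $\frac{14}{33}$, where Fedorchuk--Smyth \cite{FS} contract the trigonal divisor to a triple conic with two lines. Our curves $Z$ generalize theirs. The modularity principle is usually formulated for Gorenstein curves \cite{AFS16,TV}. The stacks $\cU$ and $\cU^-$ in Theorem \ref{thm:main}(2) are not of this kind.
\end{rem}

\begin{rem}[What is not proved]
These results fall short of a complete Hassett--Keel program in any new genus. Theorem \ref{thm:main} describes open subsets of the log canonical models, and other loci may be modified at the same walls. We do not treat the Maroni strata with $N\leq2$, and we do not identify what replaces tetragonal curves.
\end{rem}

\subsection{Method of proof}
We do not pass through the intermediate models. Let $F$ be a section of a multiple of $D_\alpha$. The affine open set $\{F\neq0\}$ of $\oM_g(\alpha)$, and the wall crossing over it, depend only on the open substack $\{F\neq 0\}$ of $\ocM_g$ in codimension one. So it is enough to enlarge this substack in codimension two to a smooth stack of curves with an affine good moduli space (Proposition \ref{prop:chart}). As in Cornalba--Harris \cite{CH}, the sections $F$ come from invariant theory.

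\subsection{Triple curves}
For $m>0$, a one-parameter group of automorphisms of $Z$ acts with non-zero weights of opposite signs on the second Hilbert point and on the Chow point. We prove that the combination of the two with weight zero is polystable (Proposition \ref{prop:polystable}). This combination determines $\alpha_m$.

\subsection{Ropes}
For $m=0$, all the trigonal curves in question have the same second Hilbert point, and the GIT quotient stack is not a stack of curves. The same happens for the Chow quotient and hyperelliptic curves in \cite{ADLW}. We follow their idea of working around the split non-reduced curve, whose deformations decompose into covers and non-split structures. The additional difficulties are that the split rope is not Gorenstein, and that the local structure of the space of Hilbert points is not known in advance. We deal with the first by replacing a curve $C$ by $\bP(\omega_C)$. We deal with the second by computing the normalized blow-up along the orbit of the scroll (Proposition \ref{prop:etale}).

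\section{Preliminaries}

We work over $\bC$ and assume $g\geq7$. An open substack is called \emph{large} if its complement has codimension at least two. The \emph{slope} of $s\lambda-\delta$ is $s$, so $D_\alpha$ has slope $13/(2-\alpha)$. We write $V_d=H^0(\bP^1,\cO(d))$.

\subsection{Stacks of curves}
Let $\Curves_g$ be the algebraic stack of proper Cohen--Macaulay curves $C$ with $h^0(\cO_C)=1$ and $h^1(\cO_C)=g$. The Hodge bundle $\bE=\pi_*\omega$ and its determinant $\lambda$ are defined on it. We call $C$ \emph{canonical} if it is Gorenstein, $\omega_C$ is very ample, and $\Sym^2H^0(\omega_C)\to H^0(\omega_C^2)$ is onto. This is an open condition, and a nodal canonical curve is stable. A \emph{framing} of $C$ is an identification $\bP(H^0(\omega_C))\cong\bP^{g-1}$. Framed canonical curves form an open subscheme of the Hilbert scheme. For good moduli spaces we refer to \cite{Alp}.

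\subsection{Invariant theory}
We use the following standard results.

\begin{thm}\label{thm:git}
Let a reductive group $\Gamma$ act on an affine variety $A$, and let $x\in A$.
\begin{enumerate}
\item {\rm(Kempf \cite{Kem})} If $\Gamma$ is semisimple and the stabilizer of $x$ lies in no proper parabolic subgroup, then $\Gamma x$ is closed.
\item {\rm(Luna \cite{Lun75})} If a torus $T\subset\Gamma$ fixes $x$, then $\Gamma x$ is closed if and only if the orbit of $x$ under the centralizer of $T$ is closed.
\item {\rm(Luna \cite{Lun73})} Let $\varphi\colon A\to A'$ be an equivariant morphism of affine varieties which is \'etale at $x$ and injective on $\Gamma x$. Assume that $\Gamma x$ and $\Gamma\varphi(x)$ are closed. Then, on a saturated affine neighborhood of $x$, the map $\varphi$ is \emph{strongly \'etale}: it is the base change of an \'etale map of quotients.
\end{enumerate}
\end{thm}

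\begin{thm}[{\cite[Theorem 1.2]{AHR}}]\label{thm:slice}
Let $x$ be a smooth point, with reductive stabilizer $G$, of a quasi-separated algebraic stack locally of finite type with affine stabilizers. Then there is an affine $G$-variety $S$ with a fixed point $o$, an \'etale map from $[S/G]$ to the stack taking $o$ to $x$ and preserving its stabilizer, and a strongly \'etale map from $(S,o)$ to the space of first order deformations of $x$.
\end{thm}

To \emph{shrink} an affine $G$-variety around a closed orbit means to invert an invariant function which does not vanish on that orbit. Any closed invariant subset disjoint from the orbit can be removed in this way.

\subsection{Charts for the Hassett--Keel program}
For a section $F$ of a positive multiple of $D_\alpha$, let $\ocM_{g,F}\subset\ocM_g$ be its non-vanishing locus.

\begin{defn}
Let $0<\alpha<1$. An \emph{$\alpha$-chart} is a smooth irreducible open substack $\cU\subset\Curves_g$ of finite type with the following two properties. It has an affine good moduli space of dimension $3g-3$, and for some $F$ the intersection $\cU\cap\ocM_{g,F}$ is large both in $\cU$ and in $\ocM_{g,F}$. We let $\cU^{\pm}\subset\cU$ be the locus where some section of $\lambda^{\pm k}$ on $\cU$, with $k>0$, does not vanish.
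\end{defn}

\begin{prop}\label{prop:chart}
The good moduli space of an $\alpha$-chart $\cU$ is the open subset $U=\{F\neq 0\}$ of $\oM_g(\alpha)$. For $0<\epsilon\ll1$, the preimage $U^\pm$ of $U$ in $\oM_g(\alpha\pm\epsilon)$ is a good moduli space of $\cU^\pm$.
\end{prop}

\begin{proof}
Since both stacks are smooth,
\begin{equation}\label{eq:hartogs}
H^0(\cU,\lambda^k)=H^0(\ocM_{g,F},\lambda^k)\qquad\text{for all }k\in\mathbb Z.
\end{equation}
For $k=0$ the right side is the degree zero part of the log canonical ring localized at $F$. This proves the first claim and shows that $D_\alpha$ is big.

For $\alpha'$ near $\alpha$, the divisor $D_{\alpha'}$ is the pullback of a big klt adjoint divisor on $\oM_g$. By \cite[Corollary 1.1.9]{BCHM}, the bigraded section ring of $D_{\alpha-\epsilon_0}$ and $D_{\alpha+\epsilon_0}$ is finitely generated for small $\epsilon_0$. Varying the character of the grading torus gives morphisms $\oM_g(\alpha\pm\epsilon)\to\oM_g(\alpha)$. Localizing the ring at $F$ shows that $U^\pm$ is the Proj of the section ring of $D_{\alpha\pm\epsilon}$ on $\ocM_{g,F}$. There $D_\alpha$ is torsion, so $D_{\alpha\pm\epsilon}$ is a positive multiple of $\pm\lambda$. By \eqref{eq:hartogs},
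\[
U^\pm=\Proj\bigoplus_{k\geq0}H^0(\cU,\lambda^{\pm k}).
\]
The non-vanishing locus of a section of $\lambda^{\pm k}$ is affine over $\cU$, hence cohomologically affine. Therefore $\cU^\pm\to U^\pm$ is a good moduli space.
\end{proof}

\subsection{Hilbert and Chow points}\label{sec:HC}
A framed canonical curve has a second Hilbert point in the Grassmannian $\Gr$ of $(3g-3)$-dimensional quotients of $\Sym^2\bC^g$. It also has a Chow point. Fix integers $p>0$ and $q\geq0$. If $q>0$, let $X$ be the normalization of the closure of the set of pairs (Hilbert point, Chow point) of smooth canonical curves, polarized by $\cO(p,q)$. If $q=0$, define $X$ in the same way from Hilbert points alone.

On $\ocM_g$, the Pl\"ucker vector of $\Sym^2\bE\to\pi_*\omega^2$ is a form of degree $6g-6$ on $\bE$ with values in $13\lambda-\delta$. The Chow form is the Deligne pairing of two sections of $\omega$. It has degree $4g-4$ and values in $12\lambda-\delta$. Since $\ocM_g$ is normal, an $\SL(g)$-invariant section $F$ on $X$ gives a section on $\ocM_g$, also called $F$, of a multiple of
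\[
p\left(\left(7+\tfrac6g\right)\lambda-\delta\right)+q\left(\left(8+\tfrac4g\right)\lambda-\delta\right).
\]
This class has slope
\begin{equation}\label{eq:slope}
s(p,q)=7+\frac6g+\frac{q}{p+q}\cdot\frac{g-2}{g}.
\end{equation}
The section $F$ vanishes wherever the Pl\"ucker vector does. In particular it vanishes on $\Delta_i$ for $i\geq1$, because a separating node is a base point of $\omega$.

\begin{lem}\label{lem:criterion}
Let $\cU\subset\Curves_g$ be smooth, irreducible, open and of finite type. Let $F$ be an invariant section on $X$, and let $\psi\colon\cU\to[X_F/\PGL(g)]$ be a good moduli space morphism. Assume that:
\begin{enumerate}
\item $\psi$ restricts to an isomorphism between large open substacks;
\item the nodal canonical curves form a large open substack of $\cU$, which meets $\Delta_0$, and on which $\psi$ is given by Hilbert and Chow points;
\item $X_F$ contains a stable point.
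\end{enumerate}
Then $\cU$ is an $\alpha$-chart for $\alpha=2-13/s(p,q)$.
\end{lem}

\begin{proof}
By (3), the good moduli space $X_F\git\PGL(g)$ has dimension $3g-3$. By (2), $\cU\cap\ocM_{g,F}$ is large in $\cU$. It remains to show that every prime divisor $E$ of $\ocM_{g,F}$ meets $\cU$.

For $E=\Delta_0$ this is assumed. Otherwise the general member of $E$ is smooth, and it is neither hyperelliptic nor trigonal, because these loci have codimension at least three. By Petri's theorem such a curve is cut out by quadrics. So framed curves of this kind map injectively and birationally to the normal variety $X$, and this map is an open immersion. Hence $E$ determines a prime divisor of $X_F$. By (1) and (2), that divisor also comes from a prime divisor $E'$ of $\cU\cap\ocM_g$. Then $E$ and $E'$ define the same valuation, so they coincide because $\ocM_g$ is separated.
\end{proof}

\subsection{Curves on scrolls}\label{sec:scroll}
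Fix $m$, $N$ and $b$ as in Theorem \ref{thm:main}, and put $a=b-m$. Then $N=a-m+2\geq3$. Let $\bF\cong\bF_m$ be the scroll of type $(a,b)$ in $\bP^{g-1}$, with hyperplane class $L$ and ruling $\ell$. Choose fiber coordinates $x,y$ such that
\[
H^0(\bF,L)=V_a\,y\oplus V_b\,x.
\]
For $m>0$ the negative section is $x=0$. A trigonal curve of Maroni invariant $m$ is a member $Y_f=\{f=0\}$ of $|3L-(g-4)\ell|=|L-K_\bF|$, where
\[
f=f_0y^3+f_1y^2x+f_2yx^2+f_3x^3,\qquad f_i\in V_{N+im}.
\]

\begin{lem}\label{lem:scroll}
For every $f\neq0$, the curve $Y_f$ is canonical, and the quadrics containing it cut out $\bF$. Outside a subset of codimension two in the space of all $f$, it is nodal and contains no ruling.
\end{lem}

\begin{proof}
By adjunction $\omega_{Y_f}=L|_{Y_f}$. For $j=0,1,2$ the line bundle $K_\bF+(j-1)L$ has $H^0=H^1=0$, so $H^0(\bF,jL)=H^0(\omega_{Y_f}^j)$. The first claim follows, since $\bF$ is projectively normal and cut out by quadrics.

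As $N\geq3$, the class $L-K_\bF$ is three times a very ample class plus a free class. So it separates $2$-jets. A singularity worse than a node at a given point therefore imposes four conditions on $f$. Containing a given ruling also imposes four conditions.
\end{proof}

\section{Triple curves}

In this section $m>0$. Fix $f_0\in V_N$ with distinct zeros $p_1,\dots,p_N$, and put
\[
Z=Z_{f_0}=\{f_0y^3=0\}\subset\bF.
\]
This is three times the rational normal curve $y=0$, together with $N$ rulings. The group $T=\bG_m$ acts on $\bF$ by scaling $x$. It preserves $Z$, and it degenerates every $Y_f$ with leading coefficient $f_0$ to $Z$.

\subsection{Deformation theory}

\begin{prop}\label{prop:defZ}
The identity component of $\Aut(Z)$ is $T$, and it is central. The deformations of $Z$ are unobstructed, and the weights of $T$ on $\mathrm T^1(Z)$ are as follows.
\[
\begin{array}{c|cccccc}
\text{weight}&-2&-1&0&1&2&3\\\hline
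\text{multiplicity}&b-1&b-2&N-3&N&b+3&b+m+3
\end{array}
\]
The part of weight $\geq0$ consists of the deformations inside $\bF$. The part of weight $\leq0$ consists of locally trivial deformations.
\end{prop}

\begin{proof}
By Lemma \ref{lem:scroll}, $\Aut(Z)$ is the stabilizer of $Z$ in $\Aut(\bF)$. It preserves both sections $x=0$ and $y=0$, and permutes $N\geq3$ rulings. This gives the first claim.

We have $H^1(\cO_Z(Z))=0$, because $H^1(\cO_\bF(Z))=H^2(\cO_\bF)=0$. Hence $\mathrm T^2(Z)=0$, and there is an exact sequence
\[
H^0(T_\bF|_Z)\to H^0(\cO_Z(Z))\to\mathrm T^1(Z)\to H^1(T_\bF|_Z)\to0.
\]
The line bundle $T_{\bF/\bP^1}(-Z)$ has degree $-1$ on the rulings, so it has no cohomology. Thus $T_\bF(-Z)$ has the same cohomology as $\cO(2\ell-Z)$. By Serre duality this is $(V_{a-2}\,y\oplus V_{b-2}\,x)^\vee$, placed in degree two. It follows that $H^0(T_\bF|_Z)=H^0(T_\bF)$, and that $H^1(T_\bF|_Z)$ is an extension of $H^2(\cO(2\ell-Z))$ by $H^1(T_\bF)$.

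A variation of $f_i$ has weight $i$. The vector fields $V_m\,x\partial_y$ remove $m+1$ dimensions in weight one. The remaining vector fields and the scaling of $f$ remove four dimensions in weight zero. This gives the multiplicities in weights $\geq 0$.

The space $H^1(T_\bF)=H^1(\bP^1,\cO(-m))\,y\partial_x$ has weight $-1$ and dimension $m-1$. Classes in $H^2(\cO(2\ell-Z))$ are represented by vector fields on the base multiplied by $f_0\,y/x$ or by $f_0\,y^2/x^2$. These have weights $-1$ and $-2$, and span spaces of dimensions $a-1$ and $b-1$. This completes the table.

Finally, the sheaf $\cT^1_Z$ is a quotient of $\cO_\bF(Z)/(y^3)$, so it has positive weights. A class of weight $\leq0$ therefore maps to zero in $H^0(\cT_Z^1)$.
\end{proof}

\subsection{Stability}
Give a basis $s_i$ of a vector space integer weights $u_i$, with mean $\bar u$. Let $\Lambda$ be the $\bC[[t]]$-lattice spanned by the $t^{u_i}s_i$. For a form $\Phi$ of total degree $k$ in one or more vector variables, let $\wt(\Phi)$ be the $t$-adic order of its value at general elements of $\Lambda$. The Hilbert--Mumford index is
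\[
\mu(\Phi)=k\bar u-\wt(\Phi).
\]
It is additive in products, it is unchanged when a constant is added to all weights, and it is non-negative when $\Phi$ is semistable.

Write $\Res_d$ for the resultant on $V_d\times V_d$. Write $P_{d}$ for the Pl\"ucker vector of $\Sym^2V_d\to V_{2d}$, so that $\wt(P_d)$ is the colength of the image of $\Sym^2\Lambda$ in $V_{2d}[[t]]$.

\begin{lem}\label{lem:RNC}
Give a basis of $V_d$ weights $u_i$ with minimum $0$. For $z\in\bP^1$ let $c_z$ be the least weight of a basis vector that does not vanish at $z$, and put $c=\sum_zc_z$. Then
\[
\mu(P_d)\geq\mu(\Res_d)\geq c-2\bar u.
\]
\end{lem}

\begin{proof}
Put $\sigma=\sum u_i=(d+1)\bar u$ and $e=\wt(\Res_d)$. Let $I$ be the ideal generated by the $t^{u_i}s_i$ on $\bP^1\times\Spec\bC[[t]]$. Its multiplicity is the intersection number of two general elements of $\Lambda$, which is $e$.

For $j\geq0$, the span of the $s_i$ with $u_i\leq j$ is non-zero. So its codimension is at least the degree of its base divisor. Summing over $j$ shows that $\sigma$ is at least the colength of $I$.

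At $(z,0)$ the ideal $I$ is monomial in $t$ and a local coordinate. Let $\gamma\colon[0,\infty)\to[0,\infty)$ be the function whose graph is its Newton polygon, the polygon of the points $(\ord_zs_i,u_i)$. The local multiplicity is $e_z=2\int\gamma$, and $\gamma(0)=c_z$. The local colength is at least $\sum_{j\geq0}\gamma(j)$. This sum equals $(e_z+c_z)/2$, because $\gamma$ is linear between consecutive integers. Hence $e+c\leq2\sigma$, and
\[
\mu(\Res_d)=2d\bar u-e\geq c-2\bar u.
\]

Next take general $\xi,\eta\in\Lambda$, and consider the exact sequence
\[
0\to\bC[[t]]\xrightarrow{(\eta,-\xi)}\Lambda^{\oplus2}\xrightarrow{(\xi,\eta)}V_{2d}[[t]].
\]
With $V_d[[t]]$ in place of $\Lambda$, the determinant of this complex is $\Res_d(\xi,\eta)$ by Cayley's formula. So $\xi\Lambda+\eta\Lambda$ has colength $e+2\sigma$. Therefore $\wt(P_d)\leq e+2\sigma$, and
\[
\mu(P_d)\geq2(2d+1)\bar u-e-2\sigma=\mu(\Res_d).\qedhere
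\]
\end{proof}

\begin{prop}\label{prop:polystable}
Put $p=3g(g-2)-m(g-4)$ and $q=2m(g-3)$. Then the pair formed by the second Hilbert point and the Chow point of $Z$ is polystable for $\cO(p,q)$. Moreover $2-13/s(p,q)=\alpha_m$.
\end{prop}

\begin{proof}
We use the decompositions $H^0(\omega_Z)=V_a\oplus V_b$ and $H^0(\omega_Z^2)=V_{2a}\oplus V_{a+b}\oplus V_{2b}$. The Pl\"ucker vector of $Z$ is the product $P_aP_{ab}P_b$, where $P_{ab}$ is the Pl\"ucker vector of $V_a\otimes V_b\to V_{a+b}$. The Chow form of $Z$, evaluated at $(\xi_a,\xi_b)$ and $(\eta_a,\eta_b)$, is
\[
\Res_b(\xi_b,\eta_b)^3\prod_{i=1}^N\bigl(\xi_a(p_i)\eta_b(p_i)-\xi_b(p_i)\eta_a(p_i)\bigr).
\]

First give $V_a$ weight $0$ and $V_b$ weight $1$, as $T$ does. The mean weight is $(g+m)/2g$. The two forms have weights $(a+b+1)+2(2b+1)$ and $6b+N$, so their indices are
\[
\frac{m(g-3)}{g}=\frac q{2g}\qquad\text{and}\qquad-\frac{3g(g-2)-m(g-4)}{2g}=-\frac p{2g}.
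\]
Thus the corresponding one-parameter subgroup of $\SL(g)$ fixes the vector $v$ in the affine cone for $\cO(p,q)$ that lies over our pair. By Theorem \ref{thm:git}(2), it suffices to prove that $v$ is stable for $\SL(V_a)\times\SL(V_b)$.

Take weighted bases of $V_a$ and of $V_b$, each with minimal weight $0$. Let $\bar u,\bar w$ be the two means, and $c(u),c(w)$ the numbers of Lemma \ref{lem:RNC}. Indices are now computed with the mean $\bar u$ on $V_a$ and the mean $\bar w$ on $V_b$. The forms $P_a$, $P_{ab}$, $P_b$ and $\Res_b$ are invariant under $\SL(2)$, which acts irreducibly on $V_a$ and on $V_b$. So their indices are non-negative by Theorem \ref{thm:git}(1). The product of the $N$ bilinear factors of the Chow form has index at least
\[
\bigl(N\bar u-c(u)\bigr)+\bigl(N\bar w-c(w)\bigr).
\]
Since $p-q=3g(g-2)-m(3g-10)>0$, Lemma \ref{lem:RNC} gives
\[
\mu(v)\geq q\bigl(\mu(P_a)+N\bar u-c(u)\bigr)+q\bigl(\mu(\Res_b)+N\bar w-c(w)\bigr)\geq q(N-2)(\bar u+\bar w).
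\]
This is positive unless all weights vanish, so $v$ is stable.

Finally $p+q=(g-2)(3g+m)$. By \eqref{eq:slope} we get $s(p,q)=\frac{21g+9m+18}{3g+m}$, which corresponds to $\alpha_m$.
\end{proof}

\subsection{The flip}

\begin{thm}\label{thm:triple}
The curve $Z$ is a closed point of an $\alpha_m$-chart $\cU$. The map $U^+\dashrightarrow U^-$ is a flip with the properties listed in Theorem \ref{thm:main}(1). Every reduced curve $Y_f$ with leading coefficient $f_0$ lies in $\cU^+\setminus\cU^-$.
\end{thm}

\begin{proof}
Let $X$ be as in Section \ref{sec:HC}, with $p,q$ as in Proposition \ref{prop:polystable}. The scheme of framed canonical curves is smooth at $Z$, and $Z$ is smoothable. Let $A$ be the connected component of its smooth locus that contains $Z$. We have a birational morphism $\varphi\colon A\to X$.

A curve with the same image as $Z$ lies on $\bF$. It is therefore a divisor on $\bF$, and it has the same cycle as $Z$, so it equals $Z$. By Zariski's Main Theorem, $\varphi$ is an open immersion on an invariant neighborhood of $Z$. Since $\varphi(Z)$ is polystable, the image of this neighborhood contains an open set $X_F\ni\varphi(Z)$. We may thus regard $\cU=[X_F/\PGL(g)]$ as a smooth open substack of $\Curves_g$, consisting of canonical curves.

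We check the hypotheses of Lemma \ref{lem:criterion}. Condition (1) is clear. Shrink $X_F$ so that every component of the non-nodal locus contains $Z$. A component of codimension one would meet the linear system $|Z|$ in codimension at most one, contrary to Lemma \ref{lem:scroll}. The singular members of $|Z|$ form a divisor through $Z$. So $\cU$ contains a singular nodal canonical curve, and this curve lies in $\Delta_0$. This proves (2). By Theorem \ref{thm:slice}, in Luna's original form, $\cU\to X_F\git\PGL(g)$ is \'etale locally on the target the quotient of $\mathrm T^1(Z)$ by $\Aut(Z)$. There are weights of both signs, so there are stable points, and (3) holds. Thus $\cU$ is an $\alpha_m$-chart.

Shrink it so that it is covered by the slice. The residues of $2$-forms on $\bF$ with a simple pole along $Y_f$ trivialize $\bE$ over the space of all $f\neq0$. In this trivialization, a section of $\lambda^k$ becomes a function of $f$ that is homogeneous of degree $k\bigl((a+1)+2(b+1)\bigr)$, where $f_i$ has degree $i$. Hence $T$ acts non-trivially on $\lambda|_Z$, with the following sign. On the slice, $\cU\setminus\cU^-$ is the locus where the coordinates on the negative weight spaces vanish, and $\cU\setminus\cU^+$ is the locus where the coordinates on the positive weight spaces vanish. Proposition \ref{prop:defZ} now gives the two weighted projective spaces. Both loci have codimension at least two, since $2b-3\geq3$. So $U^+\dashrightarrow U^-$ is a flip.

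The family of curves $Y_f$ has non-negative weights, and by Proposition \ref{prop:defZ} it maps smoothly to the first locus at $Z$. After shrinking, it covers that locus. The locally trivial deformations of $Z$ form a smooth $T$-invariant formal subscheme of the slice whose tangent space contains all weights $\leq0$. It therefore contains the germ of the second locus. The singular scheme is flat in a locally trivial family, and for $Z$ it has dimension one. So, after shrinking, all curves in the second locus are non-reduced.
\end{proof}

\section{Ropes}

In this section $m=0$, so that $N=\frac{g+2}{2}\geq5$, and $\bF=\bP^1\times\bP^1$ is embedded by $\cO(N-2,1)$. We take $X$ as in Section \ref{sec:HC} with $q=0$. Then $2-13/s(p,0)=\alpha_0$.

The stabilizer of $\bF$ in $\PGL(g)$ is $H=\PGL(2)\times\PGL(2)$. Its cover $\SL(2)\times\SL(2)$ acts irreducibly on $\bC^g$. By Theorem \ref{thm:git}(1), the orbit $O\subset\Gr$ of the second Hilbert point of $\bF$ is polystable, as was observed in \cite{FJ}.

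\subsection{Deformation theory of the split rope}
Put $\cE=\cO_{\bP^1}(N)^{\oplus2}$. By a \emph{rope} we mean a square-zero extension of $\bP^1$ by $\cE^\vee$. The \emph{split rope} is $R=\Spec(\cO\oplus\cE^\vee)$. Since $H^0(T_{\bP^1}\otimes\cE^\vee)=0$, its automorphism group $G$ is that of the pair $(\bP^1,\cE)$. This is an extension of $H$ by the group $T=\bG_m$ of scalars. Consider the representations
\[
V_+=H^0(\Sym^3\cE\otimes\det\cE^\vee),\qquad V_-=H^1(T_{\bP^1}\otimes\cE^\vee),
\]
on which $T$ has weights $1$ and $-1$. An element $f\in V_+$ is an equation as in Section \ref{sec:scroll}. It also defines a triple cover $C_f=\Spec(\cO\oplus\cE^\vee)$ of $\bP^1$ \cite{Mir}. An element $e\in V_-$ is the extension class of a rope $R_e$. Both families are $G$-equivariant, and $C_0=R_0=R$.

\begin{prop}\label{prop:defR}
The deformations of $R$ are unobstructed, and $\mathrm T^1(R)=V_+\oplus V_-$.
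\end{prop}

\begin{proof}
Locally $R$ is the product of a smooth curve with $\Spec\bC[z_1,z_2]/(z_1,z_2)^2$. This is Cohen--Macaulay of codimension two, so there are no local obstructions. The first order deformations of the algebra $\bC[z_1,z_2]/(z_1,z_2)^2$ are given by binary cubics. Hence $\cT^1_R=\Sym^3\cE\otimes\det\cE^\vee\cong\cO(N)^{\oplus4}$, which has no $H^1$. So there are no global obstructions.

The sheaf $\cT^0_R$ is filtered by $\cE\otimes\cE^\vee$, $T_{\bP^1}$ and $T_{\bP^1}\otimes\cE^\vee$. The first two have weight zero and no $H^1$, so $H^1(\cT_R^0)=V_-$. The claim follows from the exact sequence $0\to H^1(\cT^0_R)\to\mathrm T^1(R)\to H^0(\cT^1_R)\to0$.
\end{proof}

For a Cohen--Macaulay curve $C$ put $\bP(\omega_C)=\Proj_C\Sym\omega_C$. The sheaf $\omega_R$ is generated by $H^0(\omega_R)=H^0(\cE(-2))$, and $\bP(\omega_R)=\bP(\cE)$ is embedded in $\bP^{g-1}$ as the scroll $\bF$. So for all $C$ in an open neighborhood of $R$, the sheaf $\omega_C$ is globally generated and $\bP(\omega_C)\to\bP^{g-1}$ is a closed immersion. We work in this neighborhood. Its stabilizers are affine, since the kernel of $\Aut(C)\to\PGL(g)$ fixes every point of $C$.

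Let $[S/G]\to\Curves_g$ and $S\to V_+\oplus V_-$ be given by Theorem \ref{thm:slice}. We shrink $S$ freely. In particular we assume that $o$ is the only point over $0$, and that $\bE|_S$ is equivariantly trivial. Let $S_\pm$ be the preimage of $V_\pm$. The families $C_f$ and $R_e$ lift equivariantly to $S$: they lift on every infinitesimal neighborhood of the origin, and $[V_\pm/G]$ is coherently complete \cite{AHR}. The lifts $V_\pm\to S_\pm$ are graded and are isomorphisms on tangent spaces. We use them to identify $S_\pm$ with $V_\pm$.

\begin{lem}\label{lem:spread}
Let $B$ be a closed $G$-invariant subset of $S\setminus S_-$ which does not meet $S_+$. Then $B$ becomes empty after shrinking $S$.
\end{lem}

\begin{proof}
Suppose that a component $B'$ of the closure of $B$ contains $o$. Then $B'\cap S_+=\{o\}$. So the complete local ring of $B'$ at $o$ is generated by finitely many $T$-homogeneous elements as a module over the power series ring in the coordinates of $V_-$. Its weights are therefore bounded on one side, and the coordinates of $V_+$ are nilpotent in it. Thus $B'\subset S_-$, a contradiction.
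\end{proof}

\subsection{Canonical models}
Let $\cC\to S$ be the universal curve, and let $\nu\colon\cY=\bP(\omega_{\cC/S})\to\cC$. Then $\cY$ is a closed subscheme of $\bP^{g-1}\times S$. Its fiber over $f\in S_+$ is $Y_f=\{f=0\}\subset\bF$; see \cite{CE,FSt}.

\begin{lem}\label{lem:Y}
After shrinking $S$, the following hold over $S\setminus S_-$.
\begin{enumerate}
\item $\cY$ is a flat family of curves, and $\nu_*\cO_\cY=\cO_\cC$ compatibly with base change.
\item On each fiber, $H^1(\cO(2))=0$ and the quadrics of $\bP^{g-1}$ surject onto $H^0(\cO(2))$.
\item The positive-dimensional fibers of $\nu$ are exactly the lines contained in fibers of $\cY$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Hilbert--Burch theorem, $\cC$ is locally defined in a smooth $S$-scheme of relative dimension three by the maximal minors of a $3\times2$ matrix $M$. The sheaf $\omega_{\cC/S}$ is the cokernel of the transpose of $M$. So $\cY$ is cut out, in a $\bP^1$-bundle with coordinates $[u:v]$, by the three entries of $M\binom uv$.

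By Lemma \ref{lem:spread}, we may assume that the fibers of $\cY$ over $S\setminus S_-$ have dimension one. The three equations then form a regular sequence on each fiber. So $\cY$ is flat, and its Koszul resolution pushes forward to the Hilbert--Burch resolution of $\cO_\cC$, after any base change. This proves (1). Statement (2) follows from Lemmas \ref{lem:scroll} and \ref{lem:spread}.

A positive-dimensional fiber of $\nu$ is a line. Conversely, the scheme of lines in the fibers of $\cY$ is proper over $S$, and the lines contracted by $\nu$ form an open subset of it. Since $N-2\geq2$, this subset contains all lines of $\cY_o=\bF$. This proves (3).
\end{proof}

By Lemma \ref{lem:Y}(2), the second Hilbert point of $\cY_s$ defines a $G$-equivariant morphism $h\colon S\setminus S_-\to\Gr$. The group $T$ acts trivially on $\Gr$.

\begin{lem}\label{lem:preimage}
After shrinking $S$, the scheme $h^{-1}(O)$ equals $S_+\setminus\{o\}$.
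\end{lem}

\begin{proof}
By Lemma \ref{lem:scroll}, $h$ is constant on $S_+\setminus\{o\}$ with value in $O$. Let $\xi$ be a tangent vector to $h^{-1}(O)$ at $f\in S_+\setminus\{o\}$. The quadrics containing the first order deformation $\cY_\xi$ cut out a trivial deformation of $\bF$. So $\cY_\xi$ is isomorphic to a divisor $Y_{f+\varepsilon f'}$. By Lemma \ref{lem:Y}(1), the deformation $\cC_\xi$ is isomorphic to $C_{f+\varepsilon f'}$. As $[S/G]\to\Curves_g$ is \'etale and $S_+$ is $G$-invariant, $\xi$ is tangent to $S_+$. Since $S_+$ is smooth, the two schemes agree near $S_+\setminus\{o\}$. Lemma \ref{lem:spread} removes the rest of $h^{-1}(O)$.
\end{proof}

\subsection{Existence of good moduli spaces}
Put $S'=S\git T$. This is a normal $H$-variety, \'etale over the cone of tensors of rank at most one in $V_+\otimes V_-$. The morphism $(S\setminus S_-)/T\to S'$ is projective and birational. Its only non-trivial fiber is $\bP(V_+)$, on which $h$ is constant. So $h$ descends to $S'$.

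Put $\widetilde S=\PGL(g)\times^HS'$, and let $\widetilde O\cong\PGL(g)/H$ be the orbit of $o$ in $\widetilde S$. This variety is normal, has the same dimension as $X$, and dominates the closure of the set of Hilbert points. So $h$ induces an equivariant morphism
\[
\varphi\colon\widetilde S\to X.
\]

\begin{prop}\label{prop:etale}
After shrinking $S$, the morphism $\varphi$ is strongly \'etale onto an open subset $X_F$, and the preimage of $O$ in $\widetilde S$ is $\widetilde O$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:preimage}, the preimage of $O$ is $\widetilde O$, and $\widetilde O\to O$ is bijective. So $\varphi$ is quasi-finite along $\widetilde O$. It restricts to a finite map, say of degree $d$, between small analytic neighborhoods of $o$ and $\varphi(o)$. We claim that $d=1$.

Let $I$ be the ideal of the closure of $O$ in $\Gr$. On $S\setminus S_-$, the ideal of $S_+$ is generated by the maximal ideal of $o\in S'$. By Lemma \ref{lem:preimage}, the ideal $I\cO_{\widetilde S}$ therefore has the same integral closure as the ideal of $\widetilde O$. Its normalized blow-up has a single exceptional divisor
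\[
E=\PGL(g)\times^H\bigl(\bP(V_+)\times\bP(V_-)\bigr).
\]
The valuation $\ord_E$ is the order of vanishing along $\PGL(g)\times^H\bP(V_+)$ in the smooth variety $\PGL(g)\times^H\bigl((S\setminus S_-)/T\bigr)$.

Let $A$ be the scheme of smooth framed canonical curves. Near a general point of $\PGL(g)\times^H\bP(V_+)$, the smooth variety just mentioned is \'etale over $A$. Moreover $\PGL(g)\times^H\bP(V_+)$ maps birationally to the trigonal locus of $A$, since a trigonal canonical curve determines its scroll and its equation on the scroll. By Petri's theorem, $A$ is birational to $X$. Hence $\ord_E$ has ramification index one and residue degree one over $\bC(X)$.

Now take the normalized blow-ups of $I$ in the two analytic neighborhoods. They are related by a finite map of degree $d$. The preimage of the exceptional set is an open part of $E$. The map is generically injective on $E$, and unramified at a general point of $E$. So $d=1$. As $X$ is normal, $\varphi$ is \'etale at $o$. The orbit $O$ is polystable, so Theorem \ref{thm:git}(3) finishes the proof.
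\end{proof}

Let $\cU\subset\Curves_g$ be the image of $[S/G]$. It is a smooth irreducible open substack.

\begin{prop}\label{prop:gms}
The second Hilbert point extends to a good moduli space morphism $\psi\colon\cU\to[X_F/\PGL(g)]$, which is an isomorphism away from $O$.
\end{prop}

\begin{proof}
Let $\widetilde\cU$ be the stack of framed curves in $\cU$. Put $\widetilde\cS=[(\PGL(g)\times S)/G]$. Then $\widetilde\cS\to\widetilde\cU$ is \'etale and surjective, and $\widetilde\cS\to\widetilde S$ is a good moduli space.

The map $\widetilde\cS\to X_F$ has two pullbacks to the smooth stack $\widetilde\cS\times_{\widetilde\cU}\widetilde\cS$. They agree on the dense locus of smooth curves, so they are equal. Thus the map descends to $\widetilde\cU\to X_F$. By \'etale descent, it suffices to show that the \'etale morphism
\[
\widetilde\cS\to\widetilde\cU\times_{X_F}\widetilde S
\]
is an isomorphism. For this we check that, for each $z\in\widetilde S$, the map of fibers $\widetilde\cS_z\to\widetilde\cU_{\varphi(z)}$ is an equivalence on $\bC$-points.

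Suppose $z\notin\widetilde O$. Then $\widetilde\cS_z$ is a point. The flat family $\cY$ defines a morphism from $\widetilde S\setminus\widetilde O$ to the Hilbert scheme of $\bP^{g-1}$. By Petri's theorem it factors generically through $\varphi$. Since $\varphi$ is \'etale and the Hilbert scheme is separated, it factors through $\varphi$ everywhere. So $\cY_z\subset\bP^{g-1}$ depends only on $\varphi(z)$. By Lemma \ref{lem:Y}, the curve $\cC_z$ is recovered by contracting the lines of $\cY_z$ and pushing forward the structure sheaf. Hence the framed curve $\cC_z$ depends only on $\varphi(z)$, and it has no non-trivial automorphisms.

Suppose $z\in\widetilde O$. Then $z$ is the only point over $\varphi(z)$, so the map of fibers is essentially surjective. The points of $\widetilde\cS_z$ are those of $[(V_+\cup V_-)/T]$. A framed isomorphism between two curves $C_f$ with $f\neq0$ commutes with the projections to $\bP^1$ and acts on $\cE$ by a scalar. So it is given by a unique element of $T$. A framed isomorphism between two ropes is the identity on $\bP^1$ and a scalar on $\cE$. It is determined by that scalar because $H^0(T_{\bP^1}\otimes\cE^\vee)=0$. Finally, $C_f$ is generically Gorenstein for $f\neq0$, so it is not a rope. Thus the map of fibers is fully faithful.
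\end{proof}

\subsection{The flip}

\begin{thm}\label{thm:rope}
After shrinking $S$, the stack $\cU$ is an $\alpha_0$-chart with closed point $R$, and $U^+\dashrightarrow U^-$ is a flip. The stack $\cU^+$ contains no rope $R_e$, and it contains $C_f$ exactly when $f$ is semistable for $\SL(2)\times\SL(2)$. The stack $\cU^-$ contains no $C_f$, and it contains $R_e$ exactly when $e$ is semistable. A general $e$ is semistable, and so is every $f$ with $Y_f$ smooth.
\end{thm}

\begin{proof}
We first study stability for $\SL(2)\times\SL(2)$, for which $V_+\cong V_N\otimes V_3$ and $V_-\cong V_{N-4}\otimes V_1$. The resultant is a non-constant invariant on $V_-$, so a general $e$ is semistable. Take a non-trivial one-parameter subgroup with weights $\pm i$ and $\pm j$ on the two factors, where $i,j\geq0$. All weights on $V_-$ are at least $-(N-4)i-j$.

If $Y_f$ is nodal, then $f$ contains a monomial of weight at least $(N-4)i+j>0$. So $f$ is stable, and $f\otimes e$ is stable for every semistable $e$. If $Y_f$ is smooth, then $f$ contains a monomial of weight at least $(N-2)i+j$, and when $i=0$ it contains one of weight $3j$. So $f\otimes e$ is stable for every $e\neq0$. Thus a point $(f,e)$ can fail to be $G$-stable only if $e=0$, or $Y_f$ is not a nodal curve, or $Y_f$ is singular and $e$ is unstable. Each of these loci has codimension at least two.

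We now check the hypotheses of Lemma \ref{lem:criterion}. Condition (3) has just been shown. Condition (1) follows from Proposition \ref{prop:gms}, because $S_+\cup S_-$ has codimension $\dim V_-=2N-6\geq4$ in $S$. For (2), shrink $S$ so that every component of the locus of non-nodal curves contains $o$. A component of codimension one would meet $S_+$ in codimension at most one. This contradicts Lemma \ref{lem:scroll}, since $C_f=Y_f$ when $Y_f$ contains no ruling. The nodal members are canonical by Lemma \ref{lem:Y}, and the singular nodal $Y_f$ lie in $\Delta_0$. Hence $\cU$ is an $\alpha_0$-chart.

By Propositions \ref{prop:etale} and \ref{prop:gms}, the diagram \eqref{eq:wall} is \'etale locally the variation of GIT for $V_+\oplus V_-$ with respect to the characters $\lambda^{\pm1}|_R$ of $G$. The maps $U^\pm\to U$ are isomorphisms over the stable locus, so they are small. As in the proof of Theorem \ref{thm:triple}, a section of $\lambda^k$ is a function of $T$-degree $gk$ that is invariant under $\SL(2)\times\SL(2)$. Its restriction to $V_+$ is an invariant of degree $gk$, and its restriction to $V_-$ is an invariant of degree $-gk$. All invariants of these degrees arise in this way. This gives the assertions about $\cU^\pm$.
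\end{proof}

\section{The tetragonal wall}

Let $g=6r-3$ with $r\geq2$. Hilbert and Chow points only give divisors of slope greater than $7$, so a different covariant is needed. We use the determinant of a Koszul complex on five sections of $\omega$. It is close in spirit to the syzygy points of \cite{DFS}, and on the tetragonal locus it plays the role of Patel's divisors \cite{Pat}.

\subsection{A Koszul determinant}
Let $W=\bC^5$. For a stable curve $C$ and a linear map $w\colon W\to H^0(\omega_C)$, consider the Koszul complex
\[
K(C,w)\colon\quad\textstyle\bigwedge^3W\to\bigwedge^2W\otimes H^0(\omega_C)\to W\otimes H^0(\omega_C^2)\to H^0(\omega_C^3),
\]
in homological degrees $3,2,1,0$. Its terms have dimensions $10$, $10g$, $15g-15$ and $5g-5$. Where it is exact, let $\vartheta(C,w)$ be the inverse of its determinant. This is homogeneous of degree $(10g-10)-10-(5g-5)=5g-15$ in $w$. With $\lambda_k=\det\pi_*\omega^k$, it takes values in
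\[
5\lambda_2-\lambda_3-10\lambda=18\lambda-2\delta.
\]

Put $P=\bP^1\times\bP^2$. A complete intersection curve of two divisors of type $(r,2)$ on $P$ has genus $g$ and dualizing sheaf $\cO(2r-2,1)$. A general tetragonal curve is of this form. Indeed, these are the covers whose two Casnati--Ekedahl bundles \cite{CE} are $\cO(2r)^{\oplus3}$ and $\cO(3r)^{\oplus2}$. This is an open condition, and the Hurwitz space is irreducible.

\begin{lem}\label{lem:tet}
Let $C\subset P$ be a smooth complete intersection as above. Then $K(C,w)$ is exact for general $w$, and $\vartheta(C,\cdot)$ is an $\SL(g)$-semistable polynomial.
\end{lem}

\begin{proof}
Let $K(P,w)$ be the analogous complex formed with the line bundle $\cO(2r-2,1)$ on $P$. The Koszul resolution of $\cO_C$ shows that $K(P,w)\to K(C,w)$ is surjective. Its kernel is two copies of the complex
\[
\beta_w\colon W\otimes V_{3r-4}\to V_{5r-6}^{\oplus3},
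\]
in degrees $1,0$. Both terms of $\beta_w$ have dimension $15r-15$.

Put $Q=\cO_{\bP^1}(2r-2)^{\oplus3}$, so that $w$ is a map $W\otimes\cO\to Q$. This map is surjective outside a set of codimension two. Its kernel then has rank two, so the sequence
\[
\textstyle 0\to\bigwedge^3W\otimes\cO\to\bigwedge^2W\otimes Q\to W\otimes\Sym^2Q\to\Sym^3Q\to0
\]
is exact. Its terms have no $H^1$, and its complex of global sections is $K(P,w)$. So $K(P,w)$ is exact outside codimension two, and its determinant is a non-zero constant.

The map $\beta_w$ is bijective when the kernel of $W\otimes\cO\to Q$ is $\cO(3-3r)^{\oplus2}$. Such $w$ exist: pull back the sequence $0\to\cO(-3)^{\oplus2}\to V_4\otimes\cO\to\cO(2)^{\oplus3}\to0$, given by second derivatives, along a self-map of $\bP^1$ of degree $r-1$.

Therefore $\vartheta(C,w)$ is a non-zero multiple of $(\det\beta_w)^2$. This polynomial is invariant under $\SL(2)\times\SL(3)$, which acts irreducibly on $H^0(\omega_C)=V_{2r-2}\otimes\bC^3$. It is semistable by Theorem \ref{thm:git}(1).
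\end{proof}

\begin{prop}\label{prop:theta}
The rational section $\vartheta$ is regular on the total space of $\Hom(W,\bE)$ over $\ocM_g$. Consequently, for $C$ as in Lemma \ref{lem:tet}, some multiple of $D_{\alpha_{\rm tet}}$ has a section that does not vanish at $[C]$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tet}, the complex $K$ is generically exact. Work over the local ring of a point of codimension one on a smooth cover. There $w$ is injective, so the first map of $K$ is split injective. Hence $H_3(K)=0$. Also $H_2(K)=0$, being a torsion submodule of a free module. So
\[
\ord\vartheta=\length H_1(K)-\length H_0(K).
\]

Let $\cK$ be the Koszul complex of sheaves on the universal curve, with terms $\cK_j=\bigwedge^jW\otimes\omega^{3-j}$ for $0\leq j\leq5$. Then $K=\pi_*\cK$. The complex $R^1\pi_*\cK$ lives in degrees $\geq2$. Its homology in degree two is the cokernel of $\bigwedge^3W\otimes\bE^\vee\to\bigwedge^2W$, which is zero. So $H_0(K)=H_0(R\pi_*\cK)$, and $H_1(K)$ surjects onto $H_1(R\pi_*\cK)$.

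If $W$ generates $\omega$, then $\cK$ is exact and $H_0(K)=0$. Over irreducible curves this holds outside codimension four. The remaining points of codimension one are given by a general $w$ over the generic point of $\Delta_i$, for $i\geq1$. There the universal curve is regular, and the base ideal of $W$ is the maximal ideal of the node. So the homology sheaves of $\cK$ are supported at the node and have lengths $1,3,3,1$. Hence $\ord\vartheta\geq3-1>0$. This proves that $\vartheta$ is regular.

Now apply to $\vartheta$ a homogeneous $\SL(g)$-invariant which does not vanish at $\vartheta(C,\cdot)$. The result is a section of a multiple of
\[
18\lambda-2\delta-\tfrac{5g-15}{g}\lambda=\left(13+\tfrac{15}g\right)\lambda-2\delta.
\]
This class is a positive multiple of $D_{\alpha_{\rm tet}}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:tet}}

If $\alpha'>\alpha$, then $D_{\alpha'}$ is a positive combination of $D_\alpha$ and the semiample class $\lambda$. If $\alpha'<\alpha$, it is a positive combination of $D_\alpha$ and $-\lambda$.

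\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $C=Y_f$ as in Section \ref{sec:scroll}. If $m>0$, transversality says that $f_0$ has distinct zeros, and we take the chart of Theorem \ref{thm:triple}. If $m=0$, we take the chart of Theorem \ref{thm:rope}. These theorems and Proposition \ref{prop:chart} give the diagram \eqref{eq:wall}, statements (1) and (2), and $[C]\in\cU^+\setminus\cU^-$.

The section $F$ does not vanish at $[C]$. So $[C]$ is outside the stable base locus of $D_\alpha$ for $\alpha\geq\alpha_m$. For $\alpha<\alpha_m$, a power of any section of a multiple of $D_\alpha$, divided by a power of $F$, is a section of a negative power of $\lambda$ on $\ocM_{g,F}$. It extends to $\cU$ by \eqref{eq:hartogs}, and it vanishes at $[C]$ because $[C]\notin\cU^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tet}]
By Proposition \ref{prop:theta}, a general tetragonal curve is outside the stable base locus for $\alpha\geq\alpha_{\rm tet}$. For $\alpha>\alpha_{\rm tet}$ the tetragonal locus is not contracted to a point, because the Torelli map does not contract it.

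Let $B=H^0(P,\cO(r,2))^{\oplus2}$. Since $\cO(r,2)$ separates $2$-jets, the pairs that define a nodal curve form a large open subset of $B$. These curves are stable. Taking residues of $3$-forms on $P$ trivializes $\bE$ over this subset. In this trivialization a section of $\lambda^k$ on $\ocM_g$ becomes a homogeneous polynomial of degree $2gk$ on $B$. More generally, sections of any line bundle on $\ocM_g$ become homogeneous polynomials on $B$, whose degree depends linearly on the class of the line bundle.

The section constructed in Proposition \ref{prop:theta} becomes a non-zero constant. Indeed, the computation in Lemma \ref{lem:tet} applies to every nodal complete intersection, so this section vanishes at none of them. Hence $D_{\alpha_{\rm tet}}$ has degree zero, and all its sections are constant on $B$. So the tetragonal locus is contracted to a point. For $\alpha<\alpha_{\rm tet}$ the degree of $D_\alpha$ is negative, so all sections of its multiples vanish on $B$.
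\end{proof}

\end{document}
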